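# Hermitian diagonalization and Jordan structure of integer matrices in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an orthonormal eigenbasis of a symmetric $n\times n$ matrix with $a$-bit integer entries, to $b$ bits of forward accuracy, in $\tilde O(n^\omega(a+b))$ bit operations. The bound does not depend on the eigenvalue gaps, and matrix multiplication reduces to this problem. For an arbitrary integer matrix we compute the characteristic polynomial and the Jordan structure in $\tilde O(n^\omega a)$ bit operations, and a Jordan basis in $\tilde O(n^3a+n^\omega b)$. The previous bound for eigenvectors and Jordan bases was $\tilde O(n^{\omega+3}a+n^4a^2+n^\omega b)$. The main tool is an algorithm that evaluates any real polynomial of degree $n$ at an integer matrix, modulo 1, in matrix multiplication time. All algorithms are Monte Carlo.

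## 1. Introduction

Throughout, $A\in\mathbb Z^{n\times n}$ has entries of at most $a$ bits. We fix $\omega\in(2,3]$ such that a recursive bilinear algorithm multiplies rational matrices in $O(n^\omega)$ operations. One may take $\omega<2.372$ [ADV], and any $\omega>9/4$ according to [OA]. Costs are in bit operations, and $\tilde O$ hides polylogarithmic factors. Our algorithms err with probability at most $n^{-c}$, for any prescribed constant $c$.

Following [Sr], a *forward-error diagonalization* is a pair $\tilde V,\tilde D$ such that
$$\|\tilde D-D\|\le 2^{-b}\|D\|,\qquad \|\tilde V-V\|\le 2^{-b}\|V\|,\qquad \|\tilde V^{-1}-V^{-1}\|\le 2^{-b}\|V^{-1}\|\tag{1}$$
for some exact diagonalization $A=VDV^{-1}$ in which $V$ has unit columns.

### Previous results

**Forward error.** Improving on Cai [Ca], Dey, Kannan, Ryder and Srivastava [DKRS] compute a Jordan form $A=VJV^{-1}$ in time $\tilde O(n^{\omega+3}a+n^4a^2+n^\omega b)$, with condition number $\kappa(V)\le 2^{\tilde O(n^3a)}$. They ask for time $n^{\omega+1}a$, for $\kappa(V)\le2^{\tilde O(n^2a)}$, and for the correct exponent of diagonalization. Srivastava's survey calls $n^{\omega+1}a$ an ambitious goal and asks for the complexity of the Hermitian case [Sr, Q1, Q2].

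**Backward error.** Backward-error diagonalization takes nearly matrix multiplication time [BGKS, Sh]. To give forward error, these methods need at least $\log(1/\mathrm{gap})$ bits of precision. The gap can be $2^{-\Omega(n^2a)}$ [ALPS], and no better lower bound is known for symmetric matrices [Sr, Q3]. This route therefore guarantees nothing below $n^{\omega+2}a$.

**Characteristic polynomial.** Kaltofen and Villard [KV] give Monte Carlo algorithms for the characteristic polynomial and Frobenius form over $\mathbb Z$. Their exponent was $2.698$, and it would be $2.5$ even with quadratic matrix multiplication. Very recently Villard [Vi] computed the characteristic polynomial over any commutative ring in $O(n^\omega)$ ring operations. He also reports a similar independent algorithm obtained by Giesbrecht. Over $\mathbb Z$, this operation count gives $\tilde O(n^{\omega+1}a)$ bit operations.

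### New results

**Theorem 1.** A forward-error diagonalization can be computed in time

- (a) $\tilde O(n^\omega(a+b))$, with $V$ unitary, if $A$ is a normal integer matrix or a Hermitian matrix of Gaussian integers;
- (b) $\tilde O(n^\omega(a+b+\log\kappa))$, given a number $\kappa$ such that $A$ has an eigenvector matrix with condition number at most $\kappa$;
- (c) $\tilde O(n^{\omega+1}a+n^\omega b)$, for every diagonalizable $A$.

**Theorem 2.** For every $A$, the characteristic polynomial, the Frobenius form and the Jordan block sizes can be computed exactly in time $\tilde O(n^\omega a)$. The Jordan matrix $J$ can be computed to $b$ bits in time $\tilde O(n^\omega a+n^2b)$.

**Theorem 3.** For every $A$, in time $\tilde O((n^3+n^{\omega+1/2})a+n^\omega b)$ one can approximate an exact Jordan form $A=VJV^{-1}$ with $\kappa(V)\le 2^{\tilde O(n^2a)}$. The matrix $J$ is obtained to $b$ bits, and every column of $V$ to relative error $2^{-b}$.

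Theorems 1 and 3 rest on the following result, in which no condition number appears. Residues modulo 1 are taken entrywise.

**Theorem 4.**

- (a) Let $f\in\mathbb R[x]$ have degree at most $n$, with coefficients given modulo 1 to $b+O(n(a+\log n))$ bits. Then $f(A)\bmod 1$ can be computed to $b$ bits in time $\tilde O(n^\omega(a+b))$.
- (b) Let $f_1,\dots,f_k$, $k\le n$, be such polynomials, with accuracies $b_j$ in place of $b$. Let $w_j\in\mathbb Z^n$ have entries of $O(a+\log n)$ bits. Then all the vectors $f_j(A)w_j\bmod 1$ can be computed, the $j$th to $b_j$ bits, in time $\tilde O((n^\omega+kn^2)a+n^{\omega-1}\sum_j b_j)$.

**Optimality.** The exponent in Theorem 1(a) cannot be improved without multiplying integer matrices faster. Given $n\times n$ matrices $B,C$, let $i,k,j$ range over the first, second and last thirds of $\{1,\dots,3n\}$. Let $E$ be symmetric with $E_{ik}=B_{ik}$, $E_{kj}=(j-k)C_{kj}$, and all other blocks zero. Consider the $j$th eigenvector of $\mathrm{diag}(1,\dots,3n)+\delta E$, scaled to have $j$th entry 1. Its $i$th entry is $\delta^2(BC)_{ij}/(j-i)+O(\delta^3\|E\|^3)$. So $BC$ can be read off with $\log(1/\delta)$ and $b$ both $O(a+\log n)$.

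For the eigenvectors of highly non-normal matrices we do not reach exponent $\omega$. Also, Theorem 3, like the theorem of [DKRS], makes no claim about $\tilde V^{-1}-V^{-1}$.

### Method and credits

We first descend from $A$ through smaller and smaller projections. This is Villard's halving scheme [Vi], which builds on [KV]. We adapt it to the integers and to matrices with many invariant factors.

The main new step is an ascent. It carries a polynomial back up to the full matrix, halving both degree and precision at each level. The rounding it uses resembles modulus switching in lattice cryptography [BV]. Computing only a window of digits is in the spirit of high-order lifting [St2].

The standard bound for merely isolating the eigenvalues is $\tilde O(n^3a)$, which is too slow for us. We reduce it to nearly quadratic time using the evaluation method of Kedlaya and Umans [KU].

## 2. Random projections

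We use fast arithmetic, Chinese remaindering, Hensel lifting and factoring over finite fields as in [GG]. We may assume that $n$ is large.

Put $\alpha=a+\lceil\log_2 n\rceil+2$, so that $\|A\|\le2^{\alpha-2}$. A monic degree-$k$ factor of the characteristic polynomial $\chi_A$ has coefficients of $O(k\alpha)$ bits. Let $\phi_1,\phi_2,\dots$ be the invariant factors of $A$, with $\phi_{i+1}\mid\phi_i$ and padded with 1's. Then $\deg\phi_i\le n/i$.

A *random integer* is uniform in $\{1,\dots,n^{c_1}\}$, for a large constant $c_1$. By the Schwartz–Zippel lemma, a nonzero polynomial of degree $O(n^2)$ is nonzero at random integers with high probability.

Let $N\in[n,2n)$ be a power of two. Choose random integer matrices $U$ of size $n\times N$ and $X$ of size $N\times n$. The *levels* are $m=1,2,4,\dots,N$. At level $m$, let $U_m$ be the first $m$ columns of $U$ and $X_m$ the first $m$ rows of $X$, and put
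$$d=4N/m,\qquad q=\phi_{\lfloor m/2\rfloor+1}.$$
Note that $\deg q\le d/2$.

**Lemma 5.** With high probability there is a nonzero integer of $n^{O(1)}\alpha$ bits such that the following holds at every level, modulo every prime not dividing it. The columns of $A^iq(A)U_m$, $i<d/2$, span the column space of $q(A)$. The rows of $X_mq(A)A^i$, $i<d/2$, span its row space.

*Proof.* The $\mathbb Q[x]$-module $q(A)\mathbb Q^n$ is a direct sum of at most $m/2$ cyclic modules. Cut their Krylov bases into runs of length at most $d/2$. At most $m/2+2n/d\le m$ runs are needed. If the columns of $U_m$ include preimages under $q(A)$ of the first vectors of the runs, the column statement holds over $\mathbb Q$.

Hence some minor of $[A^iq(A)U_m]_{i<d/2}$ of order $\operatorname{rank}q(A)$ is a nonzero polynomial in $U$, of degree at most $n$. With high probability its value is nonzero. The statement then holds modulo every prime not dividing this value, because reduction cannot increase the rank of $q(A)$. Rows are treated in the same way. ∎

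With high probability the sequence $X_1A^iU_1$ has minimal polynomial $\phi_1$. Indeed, its Hankel determinant of order $\deg\phi_1$ is a nonzero polynomial in $X_1,U_1$ of degree at most $2n$.

Let $s$ be the squarefree part of $\phi_1$. Call a prime $p>n$ *good* if it divides none of the following:

- the integer of Lemma 5;
- the Hankel determinant above;
- the discriminant of $s$;
- the determinant of a fixed integer similarity of $n^{O(1)}\alpha$ bits taking $A$ to Frobenius form [GS];
- the denominators in the matrix multiplication algorithm.

Only $n^{O(1)}\alpha$ primes are bad. We draw all primes in Sections 2–4 at random with $O(\log(nab))$ bits. With high probability they are distinct and good.

A *block* at level $m$ is an integer matrix $W$ with $O(\alpha)$-bit entries and at most $2m$ columns, including those of $U_m$. Put
$$R=(xI-A)^{-1}=\sum_{i\ge0}A^ix^{-i-1},\qquad G=X_mRW=\sum_{i\ge0}H_ix^{-i-1}.$$
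The *moments* of the block are the matrices $H_i=X_mA^iW$ for $i<2d$.

Write $S\sim T$ if $S-T$ is a polynomial matrix. Since $qR\sim Rq(A)=q(A)R$ and $RA^i\sim x^iR$, Lemma 5 gives polynomial matrices $Y_1,Y_2$ over $\mathbb F_p$ with
$$qR\sim RU_mY_1\sim Y_2X_mR.\tag{2}$$

We use the following standard solver. Suppose $BY\equiv C\pmod{x^\sigma}$ has a solution $Y$ obeying prescribed degree bounds on its rows. If all dimensions are $O(m)$, and $\sigma$ and the bounds are $O(d)$, then such a solution can be found in $\tilde O(m^\omega d)$ field operations.

To see this, compute a shifted reduced basis of $\{(y,c):By\equiv Cc\}$ by [GJV], with shifts encoding the given bounds on $y$ and the bound 0 on $c$. The basis vectors that obey the bounds generate all vectors that obey them. Their $c$-parts are constant and must span, so a constant combination of them has $c$-part $I$.

**Lemma 6.** Modulo a good prime, the following can be computed from the moments in $\tilde O(m^\omega d)$ field operations.

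- (i) A monic polynomial matrix $F$ of degree $d$ with $GF\sim0$. It satisfies $RW(qF)\sim0$.
- (ii) If $W=U_m$, a monic $E$ of degree $d$ with $(qE)X_mR\sim0$, and a polynomial matrix $P_*$ of degree less than $2d$ with
$$q^2RU_mP_*X_mR\sim q^2R.$$

*Proof.* (i) Divide $x^d$ by $q$ and apply Lemma 5. This shows that the columns of $A^dW$ lie in the span of those of $A^iW$, $i<d$. Hence the equations
$$\sum_{j=0}^dH_{i+j}F_j=0\quad(0\le i<d),\qquad F_d=I,$$
have a solution. They form a Padé problem for the reversal of $F$, so the solver finds one.

For any solution, $Z=\sum_jA^jWF_j$ satisfies $X_mA^iZ=0$ for $i<d$. By the row version of the spanning statement just proved, this holds for all $i$. That means $GF\sim0$. By (2), $qRWF\sim Y_2GF\sim0$.

(ii) By symmetry we obtain $E$ with $EG\sim0$ and $qEX_mR\sim0$. Compute a column-reduced basis $\binom{N_0}{F_0}$ of the right kernel of $[E,\,-EG]$, using [ZLS]. It has degree at most $d$, because $\binom{GF}{F}$ consists of $m$ independent kernel vectors. We have $N_0=GF_0$, and $G$ is strictly proper. So $F_0$ is itself column-reduced, and $F_0^{-1}$ is proper.

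The kernel is a direct summand, so $YN_0+ZF_0=I$ for some polynomial matrices $Y,Z$. Subtracting a left multiple of $[E,\,-EG]$ from $[Y,Z]$ makes $\deg Y<d$. Then $Z=F_0^{-1}-YG$ also has degree less than $d$. So the solver finds such a pair. Put $P_*=F_0Y$. Then
$$GP_*=N_0Y\sim0,\qquad P_*G=I-F_0Z\sim0,\qquad GP_*G=G-N_0Z\sim G.$$
By (2), $qRU_m=Y_2G+S_1$ and $qX_mR=GY_1+S_2$ with $S_1,S_2$ polynomial. Expanding, and then using (2) twice more,
$$(Y_2G+S_1)P_*(GY_1+S_2)\sim Y_2GY_1\sim qY_2X_mR\sim q^2R.\qquad∎$$

## 3. The descent

Let $w_1,\dots,w_k$ be as in Theorem 4(b). At level $m$, split them into consecutive batches of $m$ vectors, the last possibly smaller. Append each batch to $U_m$ to form a block. If $k=0$, the only block is $U_m$. Every block at level $m/2$ is a submatrix of a block at level $m$.

**Lemma 7.** The exact integer moments of all these blocks can be computed in time $\tilde O((n^\omega+kn^2)\alpha)$.

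*Proof.* At level $N$ we have $d=4$, and we multiply directly.

Suppose the moments of a block at level $m$ are known. Modulo a good prime, compute $F$ by Lemma 6(i); this does not require knowing $q$. Compute the polynomial $GF$ from the moments, and expand $G=(GF)F^{-1}$ to $4d$ terms. This takes $\tilde O(m^\omega d)$ field operations.

The entries of $H_i$, $i<4d$, have $O(d\alpha)$ bits, so $O(d\alpha)$ primes determine them. The moments at level $m/2$ are submatrices of these. Since $\omega\le3$, a level costs
$$\tilde O\big((1+k/m)\,m^\omega d^2\alpha\big)=\tilde O((n^\omega+kn^2)\alpha).\qquad∎$$

**Proof of Theorem 2.** Lemma 7 with $k=0$ gives $X_1A^iU_1$ for $i<8N$. Compute the minimal polynomial of this sequence, and its squarefree part, modulo $O(n\alpha)$ good primes. This recovers $\phi_1$ and $s$ in time $\tilde O(n^2\alpha)$.

We finish by Hensel lifting, as in [KV]. For a partition $\pi=(\pi_1\ge\pi_2\ge\cdots)$, let $s_\pi$ be the product of $x-\lambda$ over the eigenvalues whose Jordan block sizes are $\pi$. Then $s_\pi\in\mathbb Z[x]$, $s=\prod s_\pi$, and $\phi_i=\prod s_\pi^{\pi_i}$.

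Modulo one good prime $p$, compute all the $\phi_i$ in $\tilde O(n^\omega)$ operations [St1], and factor them in time $\tilde O(n^2)$. Since $s$ is squarefree modulo $p$, grouping the irreducible factors by their lists of multiplicities gives every $s_\pi\bmod p$. Lifting the factorization of $s$ to $O(n\alpha)$ bits gives the $s_\pi$ in time $\tilde O(n^2\alpha)$. Multiplying out gives the $\phi_i$ and $\chi_A$.

Finally, Pan's algorithm approximates the roots of all the $s_\pi$ to $b$ bits in time $\tilde O(n^2(\alpha+b))$ [Pa, Corollary 2.1.2]. ∎

## 4. The ascent: proof of Theorem 4

First compute the invariant factors by Theorem 2 and the moments by Lemma 7. Let $\operatorname{res}$ denote the coefficient of $x^{-1}$. At level $m$ we represent matrices and vectors in the forms
$$\mathcal E(h,P)=\operatorname{res}(hR+RU_mPX_mR)=h(A)+\sum_{i,j\ge0}A^iU_mP_{i+j+1}X_mA^j,$$
$$\mathcal K(v)=\operatorname{res}(RWv)=\sum_iA^iWv_i.$$
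Here $h$ is a scalar polynomial, $P=\sum P_ix^i$ is an $m\times m$ polynomial matrix, and $v=\sum v_ix^i$ is a polynomial vector. Padding with zeros turns a representation at level $m$ into one at level $2m$ with the same value.

**Reducing the degree modulo a good prime.** Let $h,P$ have degree $O(d)$. Write $h=q^2h_1+h'$ with $\deg h'<d$, and put
$$Q=P+q^2h_1P_*,\qquad P'=Q-(qF)\,\big[(qF)^{-1}Q(qE)^{-1}\big]_+\,(qE),$$
where $[\cdot]_+$ is the polynomial part. By Lemma 6,
$$\mathcal E(h,P)=\mathcal E(h',Q)=\mathcal E(h',P').$$
Also $P'$ is $qF$ times a strictly proper matrix times $qE$, so $\deg P'<3d$. The cost is $\tilde O(m^\omega d)$ field operations.

Similarly, subtracting $qF[(qF)^{-1}v]_+$ from $v$ preserves $\mathcal K(v)$ and makes $\deg v<2d$. For $t$ vectors belonging to one block, this costs $\tilde O(m^{\omega-1}d(m+t))$ field operations.

**Reducing the degree modulo 1.** Let $\mathcal L$ be $\mathcal E$ or $\mathcal K$. On representations of degree $O(d)$ it is a linear map with integer coefficients and norm $2^{O(d\alpha)}$. In particular, $\mathcal L(\xi)\bmod1$ depends only on $\xi\bmod1$.

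Given a real representation $\xi$ of degree $O(d)$ and a target accuracy $\beta$, the *switching step* is as follows.

1. Choose a product $M$ of $O(d\alpha+\beta)$ good primes with $M\ge2^\beta\|\mathcal L\|$.
2. Round $M\xi$ to an integer representation $\xi_0$.
3. Reduce the degree of $\xi_0$ modulo each prime, and combine the results by Chinese remaindering into $\xi_1$.

Then $\mathcal L(\xi_1)\equiv\mathcal L(\xi_0)\pmod M$. So $\xi_1/M$ has degree less than $3d$, and
$$\mathcal L(\xi_1/M)\equiv\mathcal L(\xi_0/M)\pmod 1,\qquad \|\mathcal L(\xi_0/M)-\mathcal L(\xi)\|_{\max}\le2^{-\beta}.$$
The choices of $F,E,P_*$ for different primes need not be related. Nothing is inverted over $\mathbb R$, which is why no condition number enters.

**Part (a).** Start at level 1 with $(h,P)=(f,0)$. At each level apply the switching step with $\beta=b+\lceil\log_2 n\rceil$, and pass to the next level. The incoming degree is always less than $6d$. The errors add up to at most $2^{-b}$. Level $m$ costs
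$$\tilde O\big((d\alpha+b)m^\omega d\big)=\tilde O(n^\omega(\alpha+b)).$$
At level $N$ the degree is less than 12, and we evaluate $\mathcal E$ with $O(1)$ matrix products.

**Part (b).** Put $y_j=f_j(A)w_j$, and at level $m$ put $B=d\alpha$. For every multiple $t$ of $B$ in $[0,b_j]$, we keep a representation $\mathcal K(v)$ of $2^ty_j\bmod1$ with error at most $2^{-2B}$, using the block that contains $w_j$. At level 1 these representations are read off from the digits of $f_j$.

On passing to the next level, $B$ is halved. We obtain each new value of $t$ by multiplying an existing representation by $2^B$, for the new $B$. All errors are then at most $2^{-3B}$. A switching step with $\beta=3B$ restores the degree bound and keeps the errors at most $2^{-2B}$.

There are at most $k+\sum b_j/B$ representations, and $O(B)$ primes. So a level costs
$$\tilde O\Big(B\,m^{\omega-1}d\,\big(m+k+\textstyle\sum b_j/B\big)\Big)=\tilde O\big((n^\omega+kn^2)\alpha+n^{\omega-1}\textstyle\sum b_j\big).$$

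At level $N$ we evaluate the representations directly. For each coordinate $y$ of $y_j$ this gives numbers $z_t=2^ty-n_t+\varepsilon_t$, with unknown integers $n_t$ and $|\varepsilon_t|\le2^{-2B}$. Rounding $2^Bz_t-z_{t+B}$ gives the integer $n_{t+B}-2^Bn_t$. These digits and the last $z_t$ give $y-n_0$ to $b_j$ bits in nearly linear time. ∎

## 5. Finding the eigenvalues in nearly quadratic time

A few eigenvalues may need $n^2\alpha$ bits each, but all of them together need only $O(n^2\alpha)$ bits. We compute them in time nearly linear in this total. Fix $\varepsilon>0$ and an integer $\tau\ge n\alpha$.

**Lemma 8.** Let $L\ge\tau$. Let $z_1,\dots,z_k$ be complex dyadic numbers of $O(L)$ bits with $|z_j|\le2^\alpha$. In time $\tilde O(n^\varepsilon(n\tau+kL))$ one can compute:

- (i) all values $g(z_j)$ to within $2^{-L}$, for $g\in\mathbb Z[x]$ of degree at most $n$ with $O(\tau)$-bit coefficients;
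- (ii) all sums $\sum_jc_jz_j^i$, $i\le n$, modulo Gaussian integers and to within $2^{-\tau}$, for complex dyadic $c_j$ of $O(L)$ bits.

*Proof.* Put $r=\lceil5/\varepsilon\rceil$ and $D=\lceil(n+1)^{1/r}\rceil$. If $i$ has base-$D$ digits $i_0,\dots,i_{r-1}$, write $u^{[i]}=\prod_eu_e^{i_e}$.

First consider $k'$ points $u_j\in\mathbb F_p^r$, where $p$ has logarithmic length. We claim that the matrix $(u_j^{[i]})_{j,i}$ and its transpose can be applied to a vector in time $\tilde O(D^2(n+k'))$. The argument is that of [KU].

Lift all the data to $[0,p)$. The integer results have $\tilde O(D)$ bits, so it suffices to compute them modulo all primes $\ell$ up to some bound $\tilde O(D)$. Modulo $\ell$ there are only $\ell^r=\tilde O(n)$ possible points. The matrix for all of them is a Kronecker product of $r$ Vandermonde matrices, so it and its transpose can be applied in time $\tilde O(Dn)$. For evaluation we then look up the required values. For the transpose we first add the weights of coinciding points. This proves the claim.

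Now approximate the numbers $z_j^{D^e}$, $e<r$, to $O(L)$ bits. Since $L\ge n\alpha$, this can be done with negligible effect on the required outputs. Write each approximation as $Z_{j,e}(2^\tau)$, where $Z_{j,e}(y)$ is a Laurent polynomial with $O(L/\tau)$ terms and $\tau$-bit Gaussian integer coefficients. Write $c_j=C_j(2^\tau)$ in the same way. The Laurent polynomials
$$\sum_ig_iZ_j^{[i]}\quad(j\le k)\qquad\text{and}\qquad\sum_jC_jZ_j^{[i]}\quad(i\le n)$$
have exponents in a range of length $T=O(DL/\tau)$, and coefficients of $\tilde O(D\tau)$ bits.

Work modulo $\tilde O(D\tau)$ primes $p>T$ with $p\equiv1\pmod4$, using both square roots of $-1$. Evaluate the $Z_{j,e}$ and $C_j$ at $y=1,\dots,T$.

For (i), apply the claim to these $kT$ points. Then interpolate, use Chinese remaindering, and substitute $y=2^\tau$.

For (ii), nonnegative powers of $y=2^\tau$ contribute Gaussian integers, and powers below $y^{-\tilde O(D)}$ are negligible. So only $\tilde O(D)$ coefficients are needed. Each is a fixed linear combination of the values at $1,\dots,T$, whose weights are found by transposed interpolation in $\tilde O(T)$ operations. One application of the transposed claim therefore gives that coefficient for all $i$ at once.

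The total cost is $\tilde O(D^4\tau(n+kT))=\tilde O(D^5(n\tau+kL))$. ∎

Let $\lambda_1,\dots,\lambda_\nu$ be the roots of $s$, and let $n_j$ be the multiplicity of $\lambda_j$ in $\chi_A$. Define
$$\ell_j=(\nu-1)\alpha-\log_2|s'(\lambda_j)|\ \ge0.$$
The product $\prod_js'(\lambda_j)^{n_j}$ is the resultant of $\chi_A$ and $s'$, a nonzero integer. Hence
$$\sum_jn_j\ell_j\le n^2\alpha.\tag{3}$$

For a polynomial, $\|\cdot\|$ denotes the sum of the absolute values of the coefficients. We use two published tools. For degree $k\le n$ and $L\ge n\log n$, each takes time $\tilde O(kL)$.

- **Factorization** [Pa, Theorem 2.1.1]. Given a monic $g$ with roots in the unit disc, find $z_i$ with $\|g-\prod(x-z_i)\|\le2^{-L}$.
- **Arithmetic** [Ki, KS]. Given nodes $z_i$ in the unit disc, expand $g=\prod(x-z_i)$, evaluate at the nodes, or interpolate, to within $2^{-L}$. The data must have size $2^{O(L)}$, and for interpolation so must the numbers $1/g'(z_i)$.

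We also use two elementary facts. First, dividing a polynomial of degree $O(n)$ by a monic polynomial with roots in the unit disc gives a quotient and remainder whose norms are larger by a factor of at most $2^{O(n)}$. The second is a perturbation bound.

**(★)** Let $P_1,P_2$ be monic of the same degree, at most $n\le K$, with roots in the unit disc. Suppose $\|P_1-P_2\|\le\eta\le2^{-15K}$, $P_1(z)=0$ and $|P_1'(z)|\ge2^{-2K}$. Then each $P_i$ has exactly one root, counted with multiplicity, within $2^{-5K}$ of $z$. This root $z'$ of $P_2$ satisfies $|z'-z|\le2^{5K}\eta$ and $|P_2'(z')|\ge|P_1'(z)|/2$.

Indeed, on the circle $|x-z|=\rho\le1$, both polynomials differ from $P_1'(z)(x-z)$ by at most $3^n\rho^2+2^n\eta$. So Rouché's theorem applies for $2^{5K}\eta\le\rho\le2^{-5K}$. The two derivatives differ by at most $n\eta+n^22^n|z'-z|$.

In particular, factorization, (★) and (3) give the roots of all the $s_\pi$ to $L\ge n^2\alpha$ bits in time $\tilde O(nL)$. This suffices for Theorems 1(c) and 3. Parts (a) and (b) of Theorem 1 need the next lemma.

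**Lemma 9.** Fix $c>0$. In time $\tilde O(n^{1+\varepsilon}\tau)$ one can compute, for every $j$, a number $K_j\in\{\tau,2\tau,4\tau,\dots\}$ with $\ell_j/2\le K_j\le\max(\tau,4\ell_j)$, and an approximation of $\lambda_j$ to within $2^{-cK_j}$.

*Proof.* Let $\xi_j=2^{-\alpha}\lambda_j$ and $P=\prod_j(x-\xi_j)$. Then $|\xi_j|\le1/4$ and $|P'(\xi_j)|=2^{-\ell_j}$. For a set $S$ of indices, write $P_S=\prod_{j\in S}(x-\xi_j)$. By Rouché's theorem, a monic polynomial of degree $|S|$ at distance less than $4^{-n}$ from $P_S$ has all its roots in $|x|<1/2$.

Let $C$ be a large constant. The constants in the error bounds below do not depend on $C$. We work in stages $K=\tau,2\tau,\dots$. At the start of a stage there is a set $S$ of *unfinished* roots such that:

- $\ell_j\le K$ for $j\notin S$;
- $\ell_j\ge K/4$ for $j\in S$, unless $K=\tau$;
- we know a monic $g$ of degree $|S|$ with $\|g-P_S\|\le2^{-CK}$.

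Initially $S$ contains all the roots and $g=P$. By (3), $|S|K\le4n\tau$, so $S$ is empty after $O(\log n)$ stages.

Each stage begins with three Newton steps. One such step, described in Steps 1 and 2, improves an error $\eta=2^{-L}$, with $CK\le L\le3CK$, to $\eta^{3/2}$.

*Step 1: separated nodes.* Choose a random multiple $\theta\in[0,1)$ of $2^{-K}$. Except with probability $n2^{-K}$, the polynomial $g+\theta\eta$ has no critical value of modulus less than $\rho=2^{-K-1}\eta$. Its inverse branches are then analytic on $|w|<\rho$ and bounded by 1. By Cauchy's estimate, its derivative has modulus at least $\rho$ at every root.

Factor it to accuracy $\eta^{15}$, and replace $g$ by the resulting product $\prod(x-z_i)$. Now $\|g-P_S\|\le3\eta$. By (★), with $L$ in place of $K$, also $|g'(z_i)|\ge\eta^2$.

*Step 2: Newton correction.* Put $e=P_S-g$ and $h^*=P/P_S$, and divide with remainder: $P=gh+r$. Since $P=gh^*+eh^*$, the difference $h-h^*$ is the quotient of $eh^*$ by $g$. So $\|h-h^*\|\le\eta2^{O(n)}$. The polynomial
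$$v=\sum_{j\notin S}\frac{h^*}{P'(\xi_j)(x-\xi_j)}$$
satisfies $vP_S\equiv1\pmod{h^*}$. Hence $uh^*+vP_S=1$ with $\|u\|,\|v\|\le2^{O(K)}$. Modulo $g$ we have
$$uh\equiv1-ve+u(h-h^*).$$
A Neumann series now shows that $h$ has an inverse modulo $g$ of norm $2^{O(K)}$.

Let $\tilde e$ interpolate the values $P(z_i)/h(z_i)$. Then $h\tilde e\equiv eh^*\pmod g$, so $\tilde e-e\equiv e(h^*-h)h^{-1}$. Therefore
$$\|g+\tilde e-P_S\|\le\eta^22^{O(K)}\le\eta^{3/2}/2.$$

To compute $\tilde e$, evaluate $P$ and $P'$ at the nodes by Lemma 8(i). Interpolate $r$ from $r(z_i)=P(z_i)$, and use
$$h(z_i)=\big(P'(z_i)-r'(z_i)\big)/g'(z_i).$$
All divisors have modulus at least $2^{-O(L)}$, so precision $O(L)$ suffices.

*Step 3: finishing roots.* After three Newton steps, factor $g$ to obtain $z_i$ with $\|\prod(x-z_i)-P_S\|\le2^{-3CK}$. Evaluate $P'(z_i)$ to within $2^{-2K}$. *Accept* $z_i$ if the computed modulus is at least $2^{-K}$.

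Apply (★) to $\hat P=h^*\prod(x-z_i)$ and $P$. Each accepted $z_i$ lies within $2^{-3CK+O(K)}$ of a root $\xi_j$ with $\ell_j\le2K$. Since $z_i$ is the only root of $\hat P$ in its disc, we have $j\in S$, and different accepted nodes give different $j$. Declare these roots finished, with $K_j=K$.

Conversely, let $j\in S$ have $\ell_j<K/2$. By (★) with the roles reversed, $\hat P$ has a root within $2^{-3CK+O(K)}$ of $\xi_j$. It is not a root of $h^*$, because $\xi_j$ is the only root of $P$ in that disc. So it is a node $z_i$, and that node is accepted.

Let $S'$ be the set of roots still unfinished, and let $g_1$ be the product of $x-z_i$ over the rejected nodes. Then $\|(g_1-P_{S'})P_{S\setminus S'}\|\le2^{-3CK+O(K)}$. Dividing gives $\|g_1-P_{S'}\|\le2^{-2CK}$. So the invariant holds at stage $2K$.

A stage costs $\tilde O(n^\varepsilon(n\tau+|S|K))=\tilde O(n^{1+\varepsilon}\tau)$. ∎

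## 6. Diagonalization: proof of Theorem 1

Assume $A\ne0$. Its nonzero eigenvalues have an integer product, so $\|D\|\ge1$, and absolute accuracy suffices for $D$. The spectral projector of $\lambda_j$ is
$$\Pi_j=f_j(A),\qquad f_j(x)=\frac{s(x)}{s'(\lambda_j)(x-\lambda_j)}.$$

Let $\Omega=[\Omega_1,\dots,\Omega_\nu]$ be a complex Gaussian matrix rounded to $O(\log n)$ bits, where $\Omega_j$ has $n_j$ columns. Put $Y_j=\Pi_j\Omega_j$ and $Y=[Y_1,\dots,Y_\nu]$.

The nonzero singular values of a projector are at least 1. A square Gaussian matrix of order at most $n$ has least singular value at least $n^{-O(1)}$ with high probability [Ed]. By unitary invariance, the pseudoinverses therefore satisfy $\|Y_j^+\|\le n^{O(1)}$. So $Y$ is an eigenvector matrix, and
$$\text{the $j$th block of rows of }Y^{-1}\text{ is }Y_j^+\Pi_j.\tag{4}$$

**Part (b).** We may assume that $\kappa$ is a power of two. Let $b'=C(b+\log(n\kappa))$ and $\tau=C(n\alpha+b')$, for a large constant $C$. Apply Lemma 9 with $\varepsilon=\omega-2$. By (3), $\sum K_j=O(n\tau)$.

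Treat the roots in $O(\log n)$ groups according to the value of $K_j$. In each group, Lemma 8(i) evaluates $s'$ and the integer polynomial $s\chi_A'/\chi_A$ at the roots, to $O(K_j)$ bits. The ratio of the second value to the first is $n_j$, so we learn the multiplicities.

For a set $T$ of roots, the projector $\Pi_T=\sum_{j\in T}\Pi_j$ has norm at most $\kappa$. We have $\Pi_T/(4\kappa)=f(A)$, where
$$f=\Big[s(x)\sum_{i<\nu}\sigma_ix^{-i-1}\Big]_+,\qquad\sigma_i=\frac1{4\kappa}\sum_{j\in T}\frac{\lambda_j^i}{s'(\lambda_j)}.$$
Since $|s'(\lambda_j)|\ge2^{-2K_j}$, the approximations of Lemma 9, with $c$ large, determine each summand to within $2^{-2\tau}$. So Lemma 8(ii) gives the $\sigma_i$ modulo Gaussian integers, with error $O(2^{-\tau}\log n)$.

The coefficients of $f$ are combinations of the $\sigma_i$ with integer weights of $O(n\alpha)$ bits. We therefore know their real and imaginary parts modulo 1, to the precision required by Theorem 4(a). That theorem gives the real and imaginary parts of $f(A)$ modulo 1, to $b'$ bits. The entries of $f(A)$ have modulus at most $1/4$, so these residues determine them. Thus any projector $\Pi_T$ can be computed in time $\tilde O(n^\omega(a+b'))$.

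For each binary position $t$, compute $\Pi_{T_t}$, where $T_t$ is the set of $j$ whose $t$th bit is 1. Start from $\Omega$. For each $t$ in turn, multiply block $j$ by $\Pi_{T_t}$ if $j\in T_t$, and by $I-\Pi_{T_t}$ otherwise. Each round needs one matrix product, and the final result is $Y$. Every product of these factors is again a spectral projector, so the errors grow by a factor of only $(n\kappa)^{O(1)}$.

By (4), $\|Y\|$ and $\|Y^{-1}\|$ are at most $(n\kappa)^{O(1)}$. Normalizing the columns therefore gives (1).

**Part (a).** For normal $A$, take $\kappa=1$. The eigenspaces are orthogonal, so $Y^*Y$ is block diagonal. Hence $V=Y(Y^*Y)^{-1/2}$ is a unitary eigenvector matrix.

Scale $Y$ so that its singular values lie in $[n^{-O(1)},1]$, and run the Newton–Schulz iteration $Y\leftarrow Y(3I-Y^*Y)/2$. It reaches $V$ to $b+O(1)$ bits in $O(\log(nb))$ steps. Each step amplifies errors by a constant factor.

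For a Hermitian matrix $A=A_1+\mathrm iA_2$, use the symmetric integer matrix $\begin{pmatrix}A_1&-A_2\\A_2&A_1\end{pmatrix}$. It has the same eigenvalues with doubled multiplicities. Its spectral projectors display the real and imaginary parts of those of $A$. We then form $Y$ and $V$ as before.

**Part (c).** The formula for $f_j$ gives $\|\Pi_j\|\le2^{\ell_j}$. Scale $\Omega$ to have Gaussian integer entries. Scale each $f_j$ by a power of two of size $2^{-\ell_j}n^{-O(1)}$, so that the entries of $f_j(A)\Omega_j$ have modulus at most $1/4$.

Apply Theorem 4(b) to real and imaginary parts, with accuracy $b_j=b+2\ell_j+O(\log n)$ for the columns of block $j$. After undoing the scaling, (4) gives $\|\tilde YY^{-1}-I\|\le2^{-b-4}$. Normalizing the columns then gives $\tilde V=(I+E_1)V(I+E_2)$ with $\|E_1\|,\|E_2\|\le2^{-b-2}$. This implies (1).

By (3), $\sum n_jb_j=\tilde O(nb+n^2\alpha)$. So Theorem 4(b) costs $\tilde O(n^{\omega+1}a+n^\omega b)$. The roots, the $\ell_j$ and the coefficients of the $f_j$ cost $\tilde O(n^3a+n^2b)$, by factorization of the $s_\pi$, multipoint evaluation and Horner's rule. ∎

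## 7. A Jordan basis: proof of Theorem 3

We use the principle that a generic perturbation of rank $j$ destroys the $j$ largest Jordan blocks of each eigenvalue [HM]. The facts we need are proved directly.

**Construction.** Group the nonconstant invariant factors into maximal runs of equal polynomials. Different runs have different degrees, so there are at most $\sqrt{2n}$ runs.

For a run $\phi_{j+1}=\dots=\phi_{j'}=\phi$, choose random integer matrices $B$ of size $n\times j$ and $C$ of size $j\times n$, and put $A'=A+BC$. For each index in the run, choose a random integer vector $y$.

The gcd of the minors of order $n-j$ of $xI-A$ is $\Delta_j=\prod_{i>j}\phi_i$. Since $BC$ has rank at most $j$, expanding the minors of a sum shows that
$$\Delta_j\mid\chi_{A'},\qquad\Delta_{j+1}\mid\operatorname{adj}(xI-A').$$
For a row $c$ of $C$ we have $c\operatorname{adj}(xI-A')y=\chi_{A'}-\chi_{A'+yc}$. This is divisible by $\Delta_j$, because $BC+yc$ also has rank at most $j$. Define the integer polynomial and polynomial vector
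$$\psi=\chi_{A'}/\Delta_{j+1},\qquad g=\operatorname{adj}(xI-A')y/\Delta_{j+1}.$$
Then $\phi$ divides both $\psi$ and $Cg$. Hence
$$(xI-A)g=\psi y+BCg\equiv0\pmod\phi.$$

Let $\lambda$ be a root of $\phi$ of multiplicity $e$, and expand $g=\sum_tv_t(x-\lambda)^t$. The congruence says that $(A-\lambda I)v_0=0$ and $(A-\lambda I)v_t=v_{t-1}$ for $0<t<e$. Let $V$ have as its columns the vectors $v_0,\dots,v_{e-1}$, over all indices and all roots. Then $AV=VJ$.

Since $g=\psi(x)(xI-A')^{-1}y$ is a polynomial, it equals its polynomial part $\frac{\psi(x)-\psi(A')}{x-A'}\,y$. As $\psi$ vanishes to order at least $e$ at $\lambda$, this gives
$$v_t=f(A')y,\qquad f=\psi/(x-\lambda)^{t+1}\qquad(t<e).\tag{5}$$

**Invertibility.** The determinant of $V$ is a polynomial of degree $O(n^2)$ in the random choices. It suffices to find one choice, not necessarily integral, at which it is nonzero.

Work in a basis in which $A$ is the direct sum of the companion matrices of the $\phi_i$. Fix a number $\theta$ that is not an eigenvalue. For each run, let $BC$ change the first $j$ blocks into companion matrices of powers of $x-\theta$. For index $i$, let $y$ generate block $i$.

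Then $\psi$ is $\phi$ times a power of $x-\theta$. By partial fractions, the polynomials $\phi/(x-\lambda)^{t+1}$ form a basis modulo $\phi$. So the vectors (5) for index $i$ form a basis of block $i$. Hence $\det V\neq0$ with high probability.

**Size.** The entries of $V$ are algebraic integers, and Galois conjugation permutes its columns. So $(\det V)^2$ is a nonzero integer, and $|\det V|\ge1$. By (5), every column has norm at most $2^\tau$, for some $\tau=O(n\alpha)$. Therefore
$$\kappa(V)\le\|V\|^n/|\det V|\le2^{O(n^2\alpha)}.$$
Hadamard's inequality also gives
$$\sum_vL_v\le n\tau,\qquad\text{where }L_v=\tau-\log_2\|v\|\ge0\tag{6}$$
and $v$ runs over the columns.

**Computation.** Compute the roots of the $s_\pi$ to $O(n\tau+b)$ bits, in time $\tilde O(n^3a+nb)$. For each run, compute $\psi$ by applying Theorem 2 to $A'$. The polynomial $f$ in (5) is the polynomial part of
$$\psi\cdot\sum_i\binom{i+t}{t}\lambda^ix^{-i-t-1}.$$
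One polynomial product therefore gives it to $L\ge\tau$ bits in time $\tilde O(nL)$.

Next we estimate the norm of each column $v$. Lemma 7, applied to $A'$ with fresh projections, supplies the numbers $X_1(A')^iy$ for $i\le n$. So $X_1v$ can be computed to $L\ge\tau$ bits in time $\tilde O(nL)$. With high probability,
$$\|v\|_\infty/2\le|X_1v|\le n^{O(1)}\|v\|_\infty.$$
Indeed, once the other entries of $X_1$ are fixed, at most one value of the entry multiplying the largest coordinate of $v$ violates the lower bound.

Doubling $L$ until $X_1v$ is resolved determines $\|v\|$ up to a factor $n^{O(1)}$, at cost $\tilde O(n(\tau+L_v))$. Now scale $f$ by a power of two so that $n^{-O(1)}\le\|f(A')y\|\le1/4$. Compute the scaled coefficients to $b+O(\tau)$ bits. By (6), all this scalar work costs $\tilde O(n^3a+n^2b)$.

Finally, apply Theorem 4(b) to $A'$ and to the real and imaginary parts of the scaled polynomials, with accuracy $b+O(\log n)$. This gives every column to relative error $2^{-b}$. A run with $k$ columns costs $\tilde O(n^\omega a+kn^2a+kn^{\omega-1}b)$. There are at most $\sqrt{2n}$ runs and $n$ columns in all, which gives the stated bound. ∎

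**Remark.** [DKRS] also bound the condition number of the computed matrix $\tilde V$. We can ensure $\kappa(\tilde V)\le2^{O(n^2\alpha)}$. This is automatic when $b$ exceeds a large multiple of $n\tau$. Otherwise, add to each column a rounded Gaussian vector of relative size $2^{-b}n^{-O(1)}$. With high probability each column then has relative distance at least $2^{-b}n^{-O(1)}$ from the span of the others, and (6) gives the bound.
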